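\documentclass[a4paper,12pt]{article}
\usepackage{amssymb,amsmath}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{The}{Theorem}[subsection]
\newtheorem{Lem}[The]{Lemma}
\newtheorem{Prop}[The]{Proposition}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cX}{{\cal X}}
\newcommand{\cY}{{\cal Y}}
\newcommand{\cJ}{{\cal J}}
\newcommand{\cL}{{\cal L}}
\newcommand{\cT}{{\cal T}}
\newcommand{\cM}{{\cal M}}
\newcommand{\eps}{\varepsilon}
\newcommand{\db}{\bar\partial}
\newcommand{\pf}{\noindent{\it Proof.} }
\newcommand{\qed}{\hfill$\Box$\vspace{2ex}}
\begin{document}

\begin{center}
{\Large\bf Transcendental Wronskians and Invariance of Plurigenera in Unpolarized Families\footnote{Mathematics Subject Classification: 32G05, 32J27, 32U05, 32W20}}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent{\small{\bf Abstract.} Consider a smooth family of compact complex manifolds carrying a strictly positive current $\alpha+dd^c\rho$, where the smooth $(1,1)$-form $\alpha$ is only required to be closed along the fibres. We prove that the plurigenera, twisted by any semipositive line bundle, are constant. The fibres need be neither K\"ahler nor Moishezon, and no polarization is assumed. The known projective, Moishezon and K\"ahler cases thus receive a common proof that does not use the minimal model program. The main step is to show that the fibrewise metrics with minimal singularities on an adjoint class vary plurisubharmonically up to a bounded error. For this we construct a transcendental analogue of the Wronskian by concentrating Monge-Amp\`ere mass at a point. It takes over the role played by the effective generation of multiplier ideal sheaves in the projective case.}

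\subsection{Introduction}

Let $\pi:\cX\to\Delta$ be a proper holomorphic submersion onto a disc, with connected fibres $X_t$ of dimension $n$. Fix a Hermitian metric $\omega$ on $\cX$ and write $dd^c=\frac{i}{2\pi}\partial\db$. When $\pi$ is projective, Siu ([Siu98], [Siu02]) proved that the plurigenera $h^0(X_t,mK_{X_t})$ are independent of $t$, even after a semipositive twist. The ample line bundle enters his proof through an effective global generation theorem for multiplier ideal sheaves. Popovici ([Pop06]) obtained a local version of this tool, whose generators are eigenfunctions of Toeplitz concentration operators. The aim of this paper is to set up a concentration procedure that needs no holomorphic sections, and to apply it to families subject only to the following condition.

\begin{itemize}
\item[$(\star)$] {\it Near each fibre there exist a smooth real $(1,1)$-form $\alpha$, whose restriction to every fibre is closed, and a quasi-psh function $\rho$, such that $\alpha+dd^c\rho\geq\omega$.}
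\end{itemize}

The form $\alpha$ need not be closed on $\cX$, so the family need not be polarized. The function $\rho$ may have poles, so the fibres need not be K\"ahler, although they lie in Fujiki's class ${\cal C}$. Condition $(\star)$ holds if the fibres are K\"ahler, by the Kodaira-Spencer stability theorem. It holds if $\cX$ is, locally over $\Delta$, bimeromorphic to a K\"ahler manifold, and hence if the fibres are Moishezon (see [RT22]). It is stable under fibre products, so it also covers families of neither kind.

\begin{The}\label{T1} Assume $(\star)$, and let $L\to\cX$ be a line bundle with a smooth metric of semipositive curvature. For every $m\geq1$, every section of $mK_{X_t}+L_{|X_t}$ extends to a neighbourhood of $X_t$. Consequently $h^0(X_t,mK_{X_t}+L_{|X_t})$ is independent of $t$.
\end{The}

For trivial $L$, several cases are known. Moishezon fibres were treated by Rao and Tsai ([RT22]). The case of K\"ahler fibres is Siu's conjecture ([Siu02, Conjecture 0.4]). Partial results are due to Levine ([Lev83]) and Cao-P\u aun ([CP20]), and nef canonical bundles were handled in [DNWZ26] and [CRW26]. Very recently, Li, P\u aun, Wang and Zhou ([LPWZ26]) proved the conjecture for K\"ahler families by means of the K\"ahler minimal model program; see also [LW26]. Hu and Liu ([HL26]) then proved it, in logarithmic form, for arbitrary families with K\"ahler fibres; see also [LR26].

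We use none of these results. To our knowledge, Theorem \ref{T1} is new for unpolarized families of non-K\"ahler manifolds, and the twisted statement is new even for unpolarized families of K\"ahler manifolds. We do not know whether $(\star)$ holds as soon as all the fibres are in class ${\cal C}$, and we do not settle the question in that generality.

Theorem \ref{T1} follows from a statement about currents. Fix a smooth relative volume form $dV$, and let $\theta_0=dd^c\log dV$ be the corresponding curvature form of $K_{\cX/\Delta}$. Let $\beta\geq0$ be a smooth closed $(1,1)$-form on $\cX$, and put $\theta=\theta_0+\beta$. The {\bf fibrewise envelope} is
$$V(x)=\sup\{\varphi(x)\ ;\ \varphi\leq0\mbox{ is $\theta$-psh on }X_{\pi(x)}\}.$$
It defines a metric with minimal singularities on each fibre where $\theta$ is pseudoeffective.

\begin{The}\label{T2} Assume $(\star)$, and suppose that $\theta$ is pseudoeffective on $X_0$. Then, on a neighbourhood of $X_0$, there is a $\theta$-psh function $\Phi$ such that $V-C\leq\Phi\leq V+C$ for some constant $C$.
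\end{The}

The idea comes from a classical construction. If $r=\binom{n+j}{n}$, the determinant of the $j$-jets of $r$ sections of a line bundle $mA$ is a section of $r(mA+\frac{j}{n+1}K)$. For $j=\eps m$, such Wronskians turn positivity of $A$ into positivity of $A+\frac{\eps}{n+1}K$. In section \ref{S2} we introduce an energy that measures the cost of concentrating Monge-Amp\`ere mass on a ball, and we compute its second variation. In section \ref{S3} we shrink the ball and obtain a Wronskian for transcendental classes. Section \ref{S4} replaces the missing polarization by the parallel transport of Demailly and P\u aun ([DP04]). In section \ref{S5} we iterate the Wronskian, on the pattern of the towers in [Siu02] and [Pau07], to carry positivity from one fibre to the nearby ones. A second iteration proves Theorem \ref{T2} in section \ref{S6}. Finally, section \ref{S7} gives an extension theorem valid under $(\star)$, and Theorem \ref{T1} follows. As in [DNWZ26] and [LPWZ26], the overall plan is to reach a psh metric on the canonical bundle through twisted Monge-Amp\`ere equations on the fibres, and then to apply $L^2$ extension.

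\vspace{1ex}

Throughout, $\iota=dd^c|t|^2$, and $C_n$ denotes constants that depend only on $n$. We freely use Bedford-Taylor theory, the compactness of normalized quasi-psh functions and Hartogs' lemma, together with the following facts.

\vspace{1ex}

\noindent{\bf (R)} ([Dem92]) Let $\gamma+dd^c\varphi\geq0$ with $\gamma$ smooth, and let $\delta>0$. On a relatively compact open set and for large $m$, there is $\varphi_m\geq\varphi$ with $\sup\varphi_m\leq\sup\varphi+1$ and $\gamma+dd^c\varphi_m\geq-\delta\omega$. It has analytic singularities $\frac1m\log\sum|g_j|^2$, where the $g_j$ generate the multiplier ideal of $e^{-m\varphi}$. On a log resolution, $dd^c\varphi_m$ is the sum of a smooth form and a divisor. The threshold for $m$ depends only on $\delta$, an atlas and the modulus of continuity of $\gamma$, so it is uniform on the fibres over a compact set.

If $p$ is a composition of smooth blow-ups and $D$ is a divisor containing its exceptional locus, there is a function $\chi\leq0$ such that $p^*(\omega+dd^c\chi)$ is a positive definite smooth form plus an effective divisor with support $D$. We call $\chi$ a {\it polar function} for $D$.

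\vspace{1ex}

\noindent{\bf (V)} Let $\vartheta$ be a smooth closed real $(1,1)$-form on a compact manifold $X$. Call a $\vartheta$-psh function $\Phi$ {\it regular} if, on some modification $p:Y\to X$,
$$p^*(\vartheta+dd^c\Phi)=\eta+[N]$$
with $\eta$ a K\"ahler form and $N$ an effective $\R$-divisor. A K\"ahler current with analytic singularities becomes regular when a small multiple of a polar function is added to its potential. By [Bou02], the volume of a big class is the supremum of $\int_Y\eta^n$ over regular functions. The volume is continuous and homogeneous, and does not decrease when a pseudoeffective class is added. It dominates $\int T_{ac}^n$ for every positive current $T$ in the class, and it is the top self-intersection for nef classes.

\subsection{Concentration energies}\label{S2}

Let $(Y,\eta)$ be a compact K\"ahler manifold of dimension $n$. For a bounded $\eta$-psh function $u$, put $\eta_u=\eta+dd^cu$ and
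$$E(u)=\int_0^1ds\int_Yu\,\eta_{su}^n=\frac1{n+1}\sum_{j=0}^n\int_Yu\,\eta_u^j\wedge\eta^{n-j}.$$
This functional is concave: $E(u')-E(u)\leq\int(u'-u)\,\eta_u^n$. If $\mu\geq0$ is a smooth measure of mass less than $\int_Y\eta^n$, its {\bf concentration energy} is
$$F(\mu)=\inf\Big\{\int_Yu\,d\mu-E(u)\ ;\ u\leq0\mbox{ bounded and $\eta$-psh}\Big\}.$$
In the spirit of [BB10], one may think of $F(\mu)$ as the normalized logarithm of the product of the largest eigenvalues of a Toeplitz concentration operator. This analogy is not used in the proofs.

We approximate $F$ as in [Ber19]. For $q>0$, Yau's theorem ([Yau78, Theorem 4]) gives a unique smooth solution of
\begin{equation}\label{MA}\eta_u^n=\mu+h\,\eta^n,\qquad h=e^{qu},\qquad\eta_u>0.\end{equation}
It depends smoothly on parameters, and $u\leq0$ by the maximum principle. By concavity of $E$, it minimizes $\int u\,d\mu-E(u)+q^{-1}\int e^{qu}\eta^n$. The minimum $F_q(\mu)$ therefore satisfies
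\begin{equation}\label{Fq}F(\mu)\leq F_q(\mu)\leq F(\mu)+q^{-1}\textstyle\int_Y\eta^n.\end{equation}

\begin{Lem}\label{sub} Let $v\leq0$ be $\eta$-psh. Suppose that, near the support of $\mu$, $v$ is smooth and $\eta_v>\gamma$ for a form $\gamma\geq0$ with $\gamma^n=\mu$. Then $F(\mu)\geq\frac n{n+1}\int v\,d\mu$.
\end{Lem}

\pf For small $\delta>0$, we have $\eta_{(1-\delta)v}\geq\delta\eta$ on $Y$, and $\eta_{(1-\delta)v}\geq\delta\eta+\gamma$ on the support of $\mu$. Let $u$ solve (\ref{MA}). At a maximum point of $(1-\delta)v-u$, the form $\eta_u$ obeys the same lower bounds, so $h\geq\delta^n$ there. Hence $u\geq v+\frac nq\log\delta$ on $Y$. Since $u\leq0$, we have $E(u)\leq\frac1{n+1}\int u\,\eta_u^n\leq\frac1{n+1}\int u\,d\mu$. Thus $F_q(\mu)\geq\frac n{n+1}\int u\,d\mu$. Let $q\to\infty$. \qed

Now let $\pi:\cY\to\Delta$ be a proper submersion, and let $\eta$ be a smooth real $(1,1)$-form on $\cY$ that is K\"ahler on each fibre. We can write $\partial\eta=dt\wedge\xi+d\bar t\wedge\varpi$, with $\xi$ of type $(1,1)$ and $\varpi$ of type $(2,0)$. Assume that
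\begin{equation}\label{tors}\xi_{|Y_0}=0\qquad\mbox{and}\qquad dd^c\eta=\iota\wedge\zeta\ \mbox{ for some form }\zeta.\end{equation}
Let $\dot\xi$ be the derivative of $\xi_{|Y_t}$ with respect to $\bar t$ at $t=0$, and put $\gamma(\eta)=2\,{\rm Re}\,\dot\xi-\zeta_{|Y_0}$. This form is linear in $\eta$. For instance, $\gamma(f(t)\Theta)=f_{t\bar t}(0)\,\Theta$ if $\Theta$ is closed and $df(0)=0$.

Let $\Xi\geq0$ be a smooth closed $(n,n)$-form on $\cY$ whose restrictions $\mu_t$ to the fibres have mass less than $\int_{Y_t}\eta^n$.

\begin{Prop}\label{var} Let $-e$ be a quasi-psh function on $Y_0$. Suppose that $\gamma(\eta)-dd^ce\geq0$ on $Y_0$, and that $\eta+e\,\iota\geq0$ on $T\cY$ at almost every point of $Y_0$. Then
$$dd^cF_q(\mu_t)+\pi_*\big((\eta+e\,\iota)\wedge\Xi\big)\geq0\qquad\mbox{at }t=0.$$
\end{Prop}

\pf Let $u$ solve (\ref{MA}) on each fibre, and put $\Omega_s=\eta+s\,dd^cu$ and $\Omega=\Omega_1$ on $\cY$. For a smooth real function $f$ and $P=\Omega_s^n$,
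$$\partial\db(fP)=\partial\db f\wedge P-f\,\partial\db P-\db(f\,\partial P)+\partial(f\,\db P).$$
Here $\pi_*(f\,\partial P)=\big(n\int_{Y_t}f\,\xi\wedge\Omega_s^{n-1}\big)dt$. Along $Y_0$ we have $\frac i{2\pi}\partial\eta\wedge\db\eta=-\iota\wedge\varpi\wedge\bar\varpi$. So, at $t=0$,
$$dd^c\pi_*(fP)=\pi_*(dd^cf\wedge P)+\iota\int_{Y_0}f\,\big(n\,\gamma(\eta)\wedge\Omega_s^{n-1}+n(n-1)\,\varpi\wedge\bar\varpi\wedge\Omega_s^{n-2}\big).$$
The term containing $\varpi$ is nonnegative when $f\geq0$. Apply this with $f=-u$, and with $f=h/q$, $s=0$. We get
$$dd^cF_q+\pi_*(\eta\wedge\Xi)\geq\pi_*Q+\iota\int_{Y_0}\gamma(\eta)\wedge\Gamma,$$
where $\Gamma=n\int_0^1(-u)\,\Omega_s^{n-1}ds+\frac nq\,h\,\eta^{n-1}\geq0$ on $Y_0$ and, with $\Upsilon=\frac{iq}{2\pi}\partial u\wedge\db u\geq0$,
$$Q=\Omega\wedge(\Xi+h\eta^n)-\frac{\Omega^{n+1}}{n+1}+\Big(\frac1{n+1}-h\Big)\eta^{n+1}+h\,\Upsilon\wedge\eta^n.$$
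Write $\Omega=\Omega'+c'\iota$ and $\eta=\eta'+c\,\iota$, with $\Omega',\eta'$ semipositive of rank $n$. The terms containing $c'$ cancel by (\ref{MA}). Dropping the nonnegative terms $\Omega'\wedge\Xi$ and $h(\Omega'+\Upsilon)\wedge\eta'^n$, we find $Q\geq c\,\iota\wedge\nu$, where
$$\nu=nh\,(\Omega+\Upsilon)\wedge\eta^{n-1}+(1-(n+1)h)\,\eta^n\qquad\mbox{on }Y_0.$$
Since $\Omega^n\geq h\eta^n$ on $Y_0$, two applications of the arithmetic-geometric mean inequality give
$$\nu\geq\big(nh^{1+1/n}+1-(n+1)h\big)\eta^n\geq0.$$
Moreover $dd^c\Gamma=\eta^n-\Omega^n+nh(\Omega-\eta+\Upsilon)\wedge\eta^{n-1}=\nu-\mu_0$ on $Y_0$. The form in the statement is thus at least $\iota$ times
$$\int_{Y_0}\big(c\,\nu+e\,\mu_0+\gamma(\eta)\wedge\Gamma\big)=\int_{Y_0}(c+e)\,\nu+\int_{Y_0}(\gamma(\eta)-dd^ce)\wedge\Gamma.$$
Both integrals are nonnegative. \qed

\subsection{Transcendental Wronskians}\label{S3}

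Fix a smooth radial psh function $\ell$ on $\C^n$ that equals $\log|z|^2$ for $|z|\geq1/2$. Then $\sigma=(dd^c\ell)^n$ is a probability measure.

Let $X$ be a compact manifold with a volume form $dV$, and $\theta_0=dd^c\log dV$. Let $\Phi$ be a regular $\vartheta$-psh function, with data $(Y,p,\eta,N)$ as in (V). Denote by $X^\circ$ the Zariski open set, disjoint from $p(N)$, over which $p$ is an isomorphism. Fix $\eps>0$ with $\eps^n<\int_Y\eta^n$, and put
$$a=\eps/(n+1).$$
For a holomorphic embedding $k$ of the unit ball into $X^\circ$, let $J(k)$ be the value at $0$ of $k^*dV/(dd^c|z|^2)^n$, and set
$$w(k)=\int\Phi\circ k\,d\sigma+\eps^{-n}F(\eps^nk_*\sigma)-a\log\big(J(k)/\eps^n\big).$$
Write $k_r(z)=k(rz)$. We will let $r\to0$.

\begin{Lem}\label{upper} Let $z$ be coordinates on $X$ centred at $x=k(0)$, defined near $\{|z|^2\leq nR^2\}$. Let $dd^c\phi_0=\vartheta$ and $\phi_0(x)=0$, and suppose that $\phi:=\Phi+\phi_0\leq M$ on this ball. Then
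$$w(k_r)\leq M+a\log\Big(\frac{\eps^n}{R^{2n}}\,\frac{(dd^c|z|^2)^n}{dV}(x)\Big)+o(1)\qquad(r\to0),$$
uniformly for $k$ in a compact set of embeddings.
\end{Lem}

\pf We may assume $\phi<M$. Let $b_j$ be the singular values of $k'(0)$. After a unitary change of $z$, and for small $r$, the measure $\mu=\eps^nk_{r*}\sigma$ is supported in $\{|z_j|\leq rb_j\ \forall j\}$. Put $L_j=\log(R^2/r^2b_j^2)$ and $L=(\prod L_j)^{1/n}$. On the polydisc $P$ of radius $R$, let
$$H=\max\big(-1,\ \max_jL_j^{-1}\log(|z_j|^2/R^2)\big).$$
Then $H=-1$ on the support of $\mu$, and $(dd^cH)^n$ has mass $L^{-n}$.

For $0\leq s\leq1$, the function $f_s=\min(0,(M+s\eps LH-\phi)\circ p)$, extended by zero, is continuous on $Y$. Let $u_s$ be the largest $\eta$-psh function below $f_s$. Then $u_0=0$, and $\eta_{u_s}^n$ is carried by $\{u_s=f_s\}$. On $\{u_s=f_s<0\}$, the psh function $\phi\circ p+u_s$ touches $(M+s\eps LH)\circ p$ from below, so its Monge-Amp\`ere measure is the smaller one there. This set thus has mass at most $(s\eps)^n$. For $s'<s$, concavity gives
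$$E(u_{s'})-E(u_s)\leq\int(f_{s'}-f_s)\,\eta_{u_s}^n\leq(s-s')\,\eps L\,(s\eps)^n.$$
Summing over fine subdivisions, we get $-E(u_1)\leq\eps^{n+1}L/(n+1)$. Testing $F$ on $u_1$ yields
$$\eps^{-n}\Big(F(\mu)+\int\phi\,d\mu\Big)\leq M-\eps L+aL=M-naL.$$
It remains to note that $nL=\sum L_j+o(1)$. \qed

Let $\hat w(k)$ be defined like $w(k)$, with $\Phi+\phi_0$ in place of $\Phi$ and a coordinate volume form in place of $dV$. Apply Proposition \ref{var} to a product family, with $e=0$, and use (\ref{Fq}). We see that
\begin{equation}\label{hatw}\hat w(k)\mbox{ is psh when $k$ varies holomorphically.}\end{equation}
Indeed, $\Xi$ can be taken to be the pull-back of $\eps^n\sigma$ under the holomorphic map $k^{-1}$.

In particular, $\hat w(k(\tau\,\cdot))$ is subharmonic in $\tau\neq0$. It is radial and bounded above, so it is nondecreasing in $|\tau|$. Hence $\lim_{r\to0}w(k_r)$ exists in $[-\infty,\infty)$.

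Join two germs $k,k'$ centred at $x$ by the line $k+\tau(k'-k)$, $\tau\in\C$, in a chart. Off the finite set where the Jacobian vanishes at $0$, the limit is subharmonic in $\tau$. It is bounded above by Lemma \ref{upper}, so it is constant. We can therefore define the {\bf Wronskian} of $\Phi$ by
$$W(x)=\lim_{r\to0}w(k_r),\qquad k(0)=x\in X^\circ.$$
By (\ref{hatw}), $W$ is $(\vartheta+a\theta_0)$-psh on $X^\circ$, or identically $-\infty$. It is bounded above, so {\it it extends to a $(\vartheta+a\theta_0)$-psh function on $X$.}

For the lower bound, fix a function $g\leq0$ on $\C^n$ that is supported in the unit ball, smooth off $0$, and equal to $\log|z|^2$ near $0$. For coordinates $z$, put $g_z=\eps\,g(z/\sqrt\eps)$. Then $dd^cg_z\geq-C_n\,dd^c|z|^2$.

\begin{Lem}\label{lower} Let $z$ be coordinates centred at $x\in X^\circ$, and let $G\leq\Phi$ be $\vartheta$-psh on $X$. Suppose that $G=\psi+g_z$ near $x$, where $\psi\leq\Phi$ is smooth and $\vartheta+dd^c\psi>0$ near $x$. Then $\eps^n<\int_Y\eta^n$, and
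$$W(x)\geq\psi(x)+a\log\frac{(dd^c|z|^2)^n}{dV}(x)-C_na.$$
\end{Lem}

\pf The function $(G-\Phi)\circ p\leq0$ extends to an $\eta$-psh function on $Y$. For small $r$, let $v$ be obtained from it by replacing $\log|z|^2$ with $\ell(z/r)+\log r^2$ near $x$. Then $v$ satisfies the hypotheses of Lemma \ref{sub} with $\gamma=\eps\,dd^c\ell(z/r)$. The first assertion follows from (V). With $k=z^{-1}$, Lemma \ref{sub} gives
$$w(k_r)\geq\Phi(x)+\frac n{n+1}(\psi-\Phi)(x)+na\Big(\log\frac{r^2}\eps+\int\ell\,d\sigma\Big)-a\log\frac{r^{2n}J(k)}{\eps^n}-o(1).$$
The terms in $\log r$ and $\log\eps$ cancel, and $\Phi(x)\geq\psi(x)$. \qed

In families we will need smooth approximations of $W$, and we will obtain them by gluing, as in [BK07]. Fix a small $r_0>0$. Let ${\cal Q}$ be the compact set of holomorphic maps $k:\{|z|<r_0\}\to\C^n$ with $k(0)=0$ and $|k-{\rm id}|\leq r_0/2$. For a chart $z$, put
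$$w_r^z(x)=\max_{k\in{\cal Q}}w\big(z^{-1}(z(x)+k_r)\big).$$

\begin{Lem}\label{charts} Let all the data depend smoothly on a parameter in a compact set, which we include in the variable $x$. On compact subsets of $X^\circ$ and of the charts, the following hold as $r\to0$.

$(a)$ We have $w_r^z\geq W-O(r)$. Moreover, $\limsup w_{r_j}^z(x_j)\leq W(x)$ whenever $r_j\to0$ and $x_j\to x$.

$(b)$ For two charts and any $M$, $\max(w_r^z,-M)-\max(w_r^{z'},-M)\to0$ uniformly.
\end{Lem}

\pf By (\ref{Fq}), $w$ is continuous in $k$ and in the parameter. Together with the monotonicity of $\hat w(k_r)$, this gives $(a)$.

If $(b)$ fails, we may exchange the charts and pass to a subsequence to reach the following situation. There are $r_j\to0$, $x_j\to x$, numbers $A>A'$, and a convergent sequence of germs $k^j$ centred at $x_j$, such that
$$w(k^j_{r_j})\geq A\qquad\mbox{and}\qquad w^z_{r_j}(x_j)\leq A'.$$
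In the chart $z-z(x_j)$, let $f_j(\tau)$ be the value of $w$ at $({\rm id}+\tau(k^j-{\rm id}))_{r_j}$. Off a finite subset of $\C$, the $f_j$ are defined on any given compact set for large $j$, and are subharmonic up to $O(r_j)$. By Lemma \ref{upper}, their regularized upper limit is bounded above, so it is constant. This constant is at least $A$, by Hartogs' lemma at $\tau=1$. It is at most $A'$, because the maps belong to ${\cal Q}$ for $\tau$ near $0$. This is a contradiction. \qed

\subsection{Parallel transport and base ideals}\label{S4}

From now on we assume $(\star)$. We shrink $\Delta$ around $0$ when convenient, so that all the data are defined over a larger disc.

By (R), we may assume that $\rho\leq0$ has analytic singularities with a rational coefficient. We absorb its divisorial part into $\alpha$. Its polar set $Z$ then has codimension at least $2$, so it contains no fibre. Each fibre carries a K\"ahler current, hence lies in class ${\cal C}$ ([DP04]) and satisfies the $\partial\db$-lemma. Let $\cX'\to\cX$ be a log resolution of $\rho$. Its fibres $X'_t$, $t\neq0$, are K\"ahler manifolds. The divisor of $\rho$ is exceptional, so $e^{-\lambda\rho}dV$ has a continuous density on $X'_t$ for small $\lambda>0$.

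The spaces $H^{1,1}(X_t,\R)$ form a smooth vector bundle. Let $\nabla$ be the $(1,1)$-projection of the Gauss-Manin connection, and trivialize the bundle as $\Delta\times\R^h$ by parallel transport along rays. All parallel transports then belong to the holonomy group $H\subset GL(h,\R)$, which is a connected Lie group. We have $\nabla_{\partial/\partial t}\,c=c_t+A(t)c$, where the real and imaginary parts of $A(t)$ lie in the Lie algebra of $H$.

\begin{Lem}\label{forms} There are smooth real $(1,1)$-forms $\alpha_c$ on $\cX$, linear in $c\in\R^h$, that represent $c$ on each fibre and satisfy
$$\partial\alpha_c=dt\wedge\xi_c+d\bar t\wedge\varpi_c,\qquad\xi_{c|X_t}=\alpha_{A(t)c|X_t},\qquad\db(\varpi_{c|X_t})=0.$$
In particular, $dd^c\alpha_c$ is divisible by $\iota$.
\end{Lem}

\pf Start with any smooth fibrewise closed representatives. The form $\xi_c+\bar\varpi_c$ is closed on $X_t$ and represents the Gauss-Manin derivative of $c$. By the $\partial\db$-lemma, it is the sum of $\alpha_{A(t)c}$, a closed $(0,2)$-form, and $db$ for some $(0,1)$-form $b$. The dimensions of the cohomology groups are constant, so $b$ can be chosen smooth in $t$ and linear in $c$. Add $dt\wedge b+d\bar t\wedge\bar b$ to $\alpha_c$. \qed

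Let $c_0$ be the class of $\alpha_{|X_0}$. After adding a smooth function to $\rho$ and rescaling $\omega$, we may assume that $\alpha=\alpha_{c_0}$ and $\alpha+dd^c\rho\geq3\omega$. Fix a small relatively compact neighbourhood $O$ of $o=(0,{\rm id})$ in $\R\times H$. For $(s,g)$ near $\overline O$, write
$$c=e^sgc_0,\qquad\rho_c=e^s\rho.$$
We choose $O$ so small that $1/2<e^s<2$ and $\alpha_{gc_0}+dd^c\rho\geq2\omega$. Then $\alpha_c+dd^c\rho_c\geq\omega$.

Through each $(t_1,s,g)$ passes the map
\begin{equation}\label{jet}t\longmapsto\Big(s+K|t-t_1|^2,\ \exp\big(-2\,{\rm Re}\,((t-t_1)A(t_1))\big)\,g\Big),\end{equation}
where $K$ is a constant. The corresponding class $c(t)$ satisfies $c_t+Ac=0$ and $c_{t\bar t}=Kc+O(1)$ at $t_1$. By Lemma \ref{forms}, the form $\alpha_{c(t)}$ satisfies (\ref{tors}) on $X_{t_1}$, and $\gamma(\alpha_{c(t)})=K\alpha_c+O(1)$ with $O(1)$ independent of $K$. We fix $K$ so large that
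\begin{equation}\label{drift}\gamma(\alpha_{c(t)})+K\,dd^c\rho_c\geq0\qquad\mbox{on }X_{t_1}.\end{equation}

Let $f$ be a function on $\cX\times\R\times H$, and let $x\in X_{t_1}$. Substitute (\ref{jet}) in $f$, take $dd^c$ on $\cX$, and evaluate at $x$. Call the result $\cL f(x,s,g)$. Then $\cL$ is a linear differential operator with smooth coefficients. It obeys the same chain rule as $dd^c$, and $\cL f\leq0$ at a local maximum of $f$. For $\lambda>0$ we set, off $Z$,
$$\cT_\lambda f=\theta+\lambda(\alpha_c-K\rho_c\,\iota)+\cL f.$$
Note that $\alpha_c-K\rho_c\,\iota+\cL\rho_c=\alpha_c+dd^c\rho_c\geq\omega$.

We now show that the minimal singularities of $\theta+\lambda\alpha_c$ move holomorphically with a very general $t$ and do not depend on $g$. Let $\vartheta$ be a class on $X_t$, and let $m\geq1$. Call a nonzero ideal sheaf $\cJ$ {\it admissible} if $p^*\vartheta-D/m$ is nef on a K\"ahler modification $p:Y\to X_t$ with $\cJ\cdot{\cal O}_Y={\cal O}(-D)$. This does not depend on $Y$.

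The sum of two admissible ideals is admissible. Indeed, let $D_1,D_2$ be their divisors and $D$ the divisor of the sum. Then $D_1-D$ and $D_2-D$ are disjoint, and a regularized maximum of potentials with poles along them is smooth. By the strong Noetherian property there is a largest admissible ideal, the {\bf base ideal} $\mathfrak b_m(\vartheta)$. We put $\mathfrak b_m(\vartheta)=0$ if no ideal is admissible. Given $\delta>0$, (R) shows that for all large $m$, uniformly in $t$ and in bounded $\vartheta$,
\begin{equation}\label{base}\vartheta+dd^c\varphi\geq\delta\omega\quad\Longrightarrow\quad\varphi\leq\textstyle\frac1m\log|\mathfrak b_m(\vartheta)|^2+O(1).\end{equation}

\begin{Prop}\label{ideals} There is a countable set $\Sigma\subset\Delta$, containing $0$, with the following properties.

$(a)$ For all $l>0$ and $m\geq1$, there is a coherent ideal sheaf on the part of $\cX$ over a neighbourhood of $\Delta\setminus\Sigma$, whose restriction to $X_t$ is $\mathfrak b_m(\theta+l\alpha_{gc_0})$ for all $t\notin\Sigma$ and $g\in H$.

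$(b)$ Over a neighbourhood of any compact set $S\subset\Delta\setminus\Sigma$, any finitely many of these nonzero ideals have a common log resolution that dominates $\cX'$ and is smooth over the base, with a relative normal crossing divisor.

$(c)$ The volume $v(l)$ of $\theta+l\alpha_{gc_0}$ on $X_t$ is independent of $t\notin\Sigma$ and $g\in H$.
\end{Prop}

\pf Consider pairs $(Y,D)$, where $Y$ is obtained from some $X'_t$, $t\neq0$, by smooth blow-ups, and $D$ is the divisor of an ideal on $X_t$. The centres and $D$ are points of successive relative cycle spaces, and these spaces have countably many irreducible components.

Each component is proper over its base, by the argument of [DP04, \S5] (see also [Fuj78]). Indeed, locally over the base, each blown-up family has a Hermitian form that is a multiple of the pull-back of $\alpha$ plus a closed form. The volume of a cycle is then determined by its homology class and by $\{\alpha_{|X_t}\}\in H^2(\cX,\R)$. So it is locally bounded on each component, and Bishop's theorem applies.

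By resolution of singularities and Noetherian induction, all the pairs therefore occur in countably many smooth families $(Y_\tau,D_\tau)_{\tau\in T^\circ}$. Here $T^\circ$ is Zariski open in a connected manifold $T$ that is proper over $\Delta$. We can also arrange that the ideals $\cJ_\tau=p_*{\cal O}(-D_\tau)$ are the restrictions of one coherent ideal on $\cX\times_\Delta T$. If $T$ maps to a point, put that point in $\Sigma$ and discard $T$.

The class $P=p^*(\theta+l\alpha_{gc_0})-D_\tau/m$ is parallel along a path in $T^\circ$ when $gc_0$ is parallel along the image path. The transports along paths that join two given points of $T^\circ$ are dense in $H$. Indeed, generic paths in $\Delta$ lift by properness, the general fibre of $T$ has finitely many components, and $\overline H$ is connected. Hence $P^n$ is independent of $(\tau,g)$, and $(c)$ follows from (V).

By [DP04, \S5], the K\"ahler cones of the very general fibres $Y_\tau$ are invariant under parallel transport. Moreover, being K\"ahler is an open condition. Therefore, if $P$ is nef for one $(\tau,g)$, it is nef for all $g$ and all very general $\tau$. We enlarge $\Sigma$ so that, for $t\notin\Sigma$, the very general $\tau$ are dense in the fibre $T_t$ and $t$ is a regular value.

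Over the regular values of $T\to\Delta$, let $\cJ_T$ be the sum of the pull-backs of the above ideal by all local sections of $T\to\Delta$. By properness and the strong Noetherian property, $\cJ_T$ is coherent. Its restriction to $X_t$ is $\sum\cJ_\tau$, where $\tau$ runs through any dense subset of $T_t$.

Enlarge $\Sigma$ so that $(b)$ holds for the countably many ideals $\cJ_T$. By generic flatness, we may also arrange that an inclusion between two of them on one fibre $X_t$, $t\notin\Sigma$, holds on all such fibres. Then $\mathfrak b_m(\theta+l\alpha_{gc_0})$ is the largest of the $\cJ_{T|X_t}$, where $T$ runs through the families for which $P$ is nef. This set of families does not depend on $(t,g)$, which proves $(a)$. \qed

\subsection{Semicontinuity of singularities}\label{S5}

Let $V_\lambda$ be the fibrewise envelope of $\theta+\lambda\alpha$.

\begin{Prop}\label{semi} For every $\lambda>0$ and $x\in\cX$,
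$$\limsup_{x'\to x,\ \pi(x')\notin\Sigma}V_\lambda(x')\geq V(x)+\lambda\rho(x)-1.$$
\end{Prop}

\pf Let $x\in X_{t_0}$. We may assume that $\theta$ is pseudoeffective on $X_{t_0}$. By (R), there is a function $\psi$ with analytic singularities on $X_{t_0}$ such that $V-1\leq\psi\leq0$ and $\theta+dd^c\psi\geq-\lambda\omega/8$. Let $Z_0\subset X_{t_0}$ be the union of the polar sets of $\psi$ and $\rho$. Let $\chi\leq0$ be smooth off $Z_0$ and tend to $-\infty$ on $Z_0$, with $dd^c\chi\geq-\omega/8$.

Identify the nearby fibres with $X_{t_0}$ by a smooth trivialization. For a large integer $J$, put $a=2/(\lambda J)$ and
$$\vartheta_j=\Big(1+\frac jJ\Big)\alpha+ja\,\theta,\qquad B_j=\Big(1+\frac jJ\Big)\rho+ja\,\psi+\frac jJ\,\chi,\qquad0\leq j\leq J.$$
On a given compact subset of $X_{t_0}\setminus Z_0$, we have $\vartheta_j+dd^cB_j\geq2\omega$ on $X_t$ for $t$ close to $t_0$. Take $J$ so large that the functions $g_z$, formed with $\eps=(n+1)a$ and suitably scaled translates of finitely many relative charts, exist at all points and satisfy $dd^cg_z\geq-\omega/2$.

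Let $U_j$ be the fibrewise envelope of $\vartheta_j$. We prove the following by induction on $j$.

\begin{itemize}
\item[$(*)_j$] {\it There is a constant $A_j$ such that, for every compact set $K_0\subset X_{t_0}\setminus Z_0$, we have $U_j+A_j\geq B_j$ on $K_0\subset X_t$ for $t$ close enough to $t_0$.}
\end{itemize}

This is clear for $j=0$. Assume $(*)_j$, and put
$$\vartheta=\vartheta_j+\alpha/J,\qquad\Phi=U_j+A_j+\rho/J,\qquad B=B_j+(\rho+\chi)/J.$$
Then $\vartheta+dd^c\Phi\geq\omega/J$ on $X_t$, and $B\geq B_{j+1}$.

Let $K_0$ be the closure of an open set. Choose a radius such that the coordinate balls of this radius centred in $K_0$ stay in a compact set disjoint from $Z_0$. Choose $M>0$ such that $B+g_z>A_j-M$ on their boundaries, where $z$ is centred at the centre of the ball. Finally, choose a compact set $K_1\subset X_{t_0}\setminus Z_0$ containing all these balls, with $\chi/J<-M$ near $\partial K_1$.

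For $t$ close to $t_0$, $(*)_j$ gives $B\leq\Phi$ on $K_1$ and $B<\Phi-M$ near $\partial K_1$. For each $y\in K_0$, with $z$ centred at $y$, we can thus define a function on $X_t$ by
$$G=\begin{cases}B+g_z&\mbox{on the ball centred at }y,\\ \max(B+g_z,\ \Phi-M)&\mbox{on the rest of }K_1,\\ \Phi-M&\mbox{outside }K_1.\end{cases}$$
It satisfies $G\leq\Phi$ and $\vartheta+dd^cG\geq\omega/J$.

Apply (R) to $\Phi$ on $X_t$, and let $\chi'$ be a polar function such that $\Phi_m+\tau\chi'$ is regular for small $\tau>0$. The Wronskian $W$ of this function is $\vartheta_{j+1}$-psh, because $\theta\geq\theta_0$. Lemma \ref{upper} gives $W\leq A_j+C$. Lemma \ref{lower}, applied to $G+\tau\chi'$, gives $W\geq B+\tau\chi'-C$ on $K_0$ off an analytic subset of $X_t$. The constant $C$ is independent of $t$, $\tau$ and $K_0$. Letting $\tau\to0$, we obtain $(*)_{j+1}$ with $A_{j+1}=A_j+2C$.

It remains to remove the constant $A_J$. By $(*)_J$, we have $B_J+\chi<U_J$ near the boundary of a large compact set, for $t$ close to $t_0$. So $\max(B_J+\chi,U_J)$ on that set extends by $U_J$ to a nonpositive $\vartheta_J$-psh function. Hence $U_J\geq B_J+\chi$ there. Since $U_J=2V_\lambda/\lambda$, this means $V_\lambda\geq\psi+\lambda\rho+\lambda\chi$.

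We may replace $\chi$ by any smaller positive multiple. This gives the assertion for $x\notin Z_0$. For $x\in Z_0$, take the upper limit along $X_{t_0}\setminus Z_0$. \qed

Suppose that $\theta$ is pseudoeffective on $X_0$. Then, for each $\lambda>0$, the class $\theta+2\lambda\alpha$ is big on some $X_t$ with $t\notin\Sigma$. By Proposition \ref{ideals}$(c)$, it is big on all of them. So $\theta$ is pseudoeffective on every fibre. In particular, $v(l)$ is positive and nondecreasing, and $v(l)/l^n$ is nonincreasing.

\subsection{Plurisubharmonic variation of envelopes}\label{S6}

We keep the assumption that $\theta$ is pseudoeffective on $X_0$. Theorem \ref{T2} will follow by letting $\lambda\to0$ in the next result.

\begin{Prop}\label{main} There are $C,\lambda_0>0$ with the following property. Let $0<\lambda<\lambda_0$, let $S\subset\Delta\setminus\Sigma$ be compact, and put $\cM=\pi^{-1}(S)\times\overline O$. Let $x\in\pi^{-1}(S)$, and let $U$ be a neighbourhood of $x$ in its fibre. Then there is a continuous function $\Phi$ near $\cM$, with values in $[-\infty,\infty)$ and smooth where finite, such that
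$$\Phi\leq0\ \mbox{ and }\ \cT_\lambda\Phi\geq0\ \mbox{ on }\cM,\qquad\sup_U\Phi(\cdot,o)\geq V_\lambda(x)-C.$$
\end{Prop}

\pf We iterate a smoothed version of the map $\Phi\mapsto(W+a\lambda\rho_c)/(1+a)$, where $W$ is the fibrewise Wronskian of $\Phi$. This map contracts additive constants, much like the iteration in the $L^{2/m}$ extension theorem of [BP10]. We trap the iterates between two barriers. Put $v=v(\lambda)$. All constants denoted $C$ or $C_1$ are independent of $\lambda,S,x,U$.

\vspace{1ex}

\noindent{\bf Step 1. Upper barriers.} Fix a point of $S\times\overline O$, and write $X=X_t$ and $\vartheta=\theta+\lambda\alpha_c$. The volume of $\vartheta$ is at most $2^nv$.

Apply (R) to the envelope of $\vartheta$ on $X'_t$, resolve the singularities, and use the continuity of the volume. We obtain a modification $p:Y\to X$, a K\"ahler form $\omega_Y$, and an effective $\R$-divisor $N$ with Green function $\Lambda=\log|s_N|^2$ and curvature $\Theta_N$. With $\vartheta_Y=p^*\vartheta-\Theta_N$, they have two properties:
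\begin{itemize}
\item $\varphi\circ p-\Lambda$ is $\vartheta_Y$-psh for every $\vartheta$-psh function $\varphi$;
\item the class of $\vartheta_Y+\omega_Y$ is K\"ahler, with volume at most $2^{n+1}v$.
\end{itemize}

Choose a smooth volume form $\mu>0$ between $e^\Lambda p^*dV$ and $e^\Lambda p^*dV+\delta\omega_Y^n$, and solve
$$\Omega^n=e^f\mu,\qquad\Omega=\vartheta_Y+\omega_Y+dd^cf>0.$$
Since $\int e^{f+\Lambda}p^*dV\leq2^{n+1}v$, the function $f$ is bounded above independently of $\delta$. So we may assume $\delta e^f\leq1/2$. On the compact set $K_0=\{\Omega\geq\omega_Y\}$ we then have $\Omega^n\leq2e^{f+\Lambda}p^*dV$. In particular, $K_0$ avoids $N$ and the exceptional locus.

For every $\vartheta$-psh $\varphi$, the function $\varphi\circ p-\Lambda-f$ attains its maximum, and only on $K_0$. Choose a smooth function $u$ on $X$ such that $u\geq f+\Lambda$, with equality near $K_0$ and with a positive gap outside a slightly larger neighbourhood $U_0$ of $K_0$. Take $u$ to be $C^2$-close to $f+\Lambda$ on $\overline U_0$. Then
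\begin{equation}\label{super}\vartheta+dd^cu<\Omega\quad\mbox{and}\quad\Omega^n<3e^udV\quad\mbox{on }\overline U_0.\end{equation}
Moreover, for every $\vartheta$-psh $\varphi$,
\begin{equation}\label{contact}\varphi-u\mbox{ attains its maximum only in }U_0,\qquad\varphi\leq u\ \Rightarrow\ \textstyle\int e^\varphi dV<2^{n+2}v.\end{equation}

Extend $u$, $\Omega$ and $U_0$ to the nearby fibres. By compactness of quasi-psh functions and Hartogs' lemma, (\ref{super}) and (\ref{contact}) persist for nearby $(t,s,g)$. So we can cover $S\times\overline O$ by finitely many compact sets, each with its own barrier $u$. By (\ref{contact}) and compactness again, $\varphi\leq u$ implies $\varphi\leq\log v+C$.

Let $\Phi\leq u+A$ be regular on a fibre, with $A$ a constant. At a point $y\in U_0$, choose centred coordinates such that $dd^c|z|^2=\Omega$ at $y$. By (\ref{super}), there is a potential $\phi_0$ with $\phi_0(y)=0$ and $u+\phi_0\leq u(y)+|z|^2$ on a ball of uniform size. For small $\eps$, Lemma \ref{upper} with $R^2=\eps$ gives
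$$W\leq(1+a)u+A+aC_1\quad\mbox{on }U_0,\qquad C_1=n(n+1)+\log3.$$
The function $(W+a\lambda\rho_c)/(1+a)$ is $\vartheta$-psh. So, by (\ref{contact}),
\begin{equation}\label{up}\frac{W+a\lambda\rho_c}{1+a}\leq u+\frac{A+aC_1}{1+a}\qquad\mbox{on the whole fibre.}\end{equation}

\noindent{\bf Step 2. A lower barrier.} Let now $X$ be the fibre of $x$, and $\vartheta=\theta+\lambda\alpha$. Let $\mu$ be the probability measure proportional to $e^{-\lambda\rho}dV$. By Skoda's uniform integrability theorem, its density is bounded in $L^2$, uniformly in $t$ and in small $\lambda$.

The equation $\langle(\vartheta+dd^c\varphi)^n\rangle=v\mu$ has a unique solution with $\sup\varphi=0$ ([BEGZ10]). By [DGG23, Theorem 1.9], applied on $X'_t$, this solution satisfies $\varphi\geq V_\lambda-C$. The constant there depends only on $n$, the $L^2$ bound and the constants in Skoda's theorem. It does not depend on $v$.

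By (V), there are regular functions on models dominating $X'_t$ whose K\"ahler forms have volumes tending to $v$. Yau's theorem modifies them into regular functions $\psi_j$ with $\sup\psi_j=0$, whose K\"ahler forms satisfy $\eta_j^n\geq(1-1/j)\,v\,p^*\mu$. Any $L^1$ limit of the $\psi_j$ has Monge-Amp\`ere measure at least $v\mu$ ([DDL21, Lemma 2.8]), so it equals $\varphi$. We can therefore fix a regular function $\psi\leq0$, with K\"ahler form $\eta_\psi$, such that
\begin{equation}\label{psi}\eta_\psi^n\geq C^{-1}v\,e^{-\lambda\rho}dV,\qquad\sup_U\psi>V_\lambda(x)-C.\end{equation}

Around each point of the model of $\psi$, choose centred coordinates $z$ on a ball of uniform size. We choose them so that $(dd^c|z|^2)^n\geq C_n^{-1}\eta_\psi^n$ at the centre and, for small $\eps$, $dd^cg_z\geq-\eta_\psi/4$.

Now fix $\eps$ small enough for this and for Step 1. We also require that $\eps^n<(\lambda/2)^n\int_{X_t}\omega^n$ for all $t$, and that $a\lambda\,p^*\alpha\leq\eta_\psi/4$.

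\vspace{1ex}

\noindent{\bf Step 3. A fixed model.} Write $l=\lambda e^s$. Choose a rational $\delta>0$ with $4\delta\leq l-l/(1+a)$ near $\overline O$, and put $l_i=i\delta$. Only finitely many indices $i$ will occur. Take $m$ large and divisible, so that (\ref{base}) holds.

Let $p:\cY\to\cX$ be a resolution of the ideals $\mathfrak b_m(\theta+l_i\alpha)$ as in Proposition \ref{ideals}$(b)$. Let $D^{(i)}$ be their divisors and $D_\rho$ the divisor of $\rho$. Let $D=\sum D_j$ be the reduced divisor formed by all of these and the exceptional locus. Choose sections $s_j$ defining the $D_j$, with norms $|s_j|\leq1$, and a polar function $\chi$ for $D$.

Put $N_i=D^{(i)}/m-l_iD_\rho$. Since $p^*\alpha-D_\rho$ is nef on the fibres, the maximality of base ideals gives $N_{i+1}\leq N_i$. Choose a smooth nonincreasing path $N(s)=\sum n_j(s)D_j$ that lies in the segment $[N_{i-2},N_{i-1}]$ whenever $l_i\leq l\leq l_{i+1}$. For $0<\tau<\delta$, put
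$$\Psi=\lambda\rho_c+\sum_jn_j(s)\log|s_j|^2+\tau\chi+f,$$
where $f$ is a smooth function on $\cY\times\R\times H$, chosen as follows.

On the fibres over $S$, the class $p^*(\theta+\lambda\alpha_c)-lD_\rho-N(s)$ is the sum of a nef class and a form $\geq\delta\,p^*\omega$. It thus becomes K\"ahler when the divisor of $\tau\chi$ is subtracted. Using a partition of unity in $(t,s,g)$, choose $f$ so that $\Psi$ is regular on each fibre. Off $D$,
\begin{equation}\label{split}\cT_\lambda\Psi=(\mbox{a smooth form on }\cY)+e\,\iota,\qquad e=K\sum_jn_j'(s)\log|s_j|^2\geq0.\end{equation}
Adding a large multiple of $|t|^2$ to $f$, we get $\cT_\lambda\Psi\geq0$ on $\cM$.

Let $\varphi$ be $(\theta+\frac\lambda{1+a}\alpha_c)$-psh on a fibre over $S$, and let $l_i\leq l\leq l_{i+1}$. We have $l/(1+a)\leq l_{i-3}$, so (\ref{base}) applies to $\varphi+(l_{i-2}-\frac l{1+a})\rho$. Hence the divisor of $\varphi$ is at least $\frac l{1+a}D_\rho+N_{i-2}$. It follows that
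\begin{equation}\label{sing}\varphi+\frac{a\lambda}{1+a}\,\rho_c+\tau\chi-\Psi\quad\mbox{is quasi-psh on }Y_t,\end{equation}
with a lower bound on $dd^c$ that is uniform on $\cM$. By compactness, this function is uniformly bounded above when $\varphi$ is.

In (\ref{sing}), take $\varphi=V+\frac\lambda{1+a}\rho_c$. Then (V) shows that the K\"ahler form of $\Psi$ has volume greater than $\eps^n$.

Let ${\cal R}$ be the set of functions $\Phi$ near $\cM$ such that $\Phi-\Psi$ is smooth on $\cY$, $\Phi$ is regular on the fibres, and $\cT_\lambda\Phi\geq0$ on $\cM$ off $D$. Every $\Phi\in{\cal R}$ has a fibrewise Wronskian $W$. We take $2\tau<a\lambda/(1+a)$ and set
$$\Phi'=\frac{W+a\lambda\rho_c}{1+a}+2\tau\chi.$$

\noindent{\bf Step 4. Smoothing.} {\it Claim: let $\Phi\in{\cal R}$ satisfy $\Phi\leq u+C_1+1$ for each barrier $u$, over the corresponding compact set. Then there is $\Phi^+\in{\cal R}$ with the same upper bounds and with $\Phi^+\geq\Phi'-\frac a{1+a}$.}

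Fix $(t_1,s,g)\in S\times\overline O$, and substitute (\ref{jet}) in $\alpha_c$ and $\Phi$. Consider the form $\theta+\lambda\alpha_{c(t)}+dd^c\Phi$, where $dd^c$ acts on the smooth part of $\Phi$ and on $\rho$, $\chi$, $\log|s_j|^2$, but not on the coefficients $e^{s(t)}$, $n_j(s(t))$. Off $D$ it is the restriction of a smooth form $\eta$ on $\cY$. This form satisfies (\ref{tors}) on $Y_{t_1}$, and $\cT_\lambda\Phi=\eta+e\,\iota$ along $Y_{t_1}\setminus D$, with $e$ as in (\ref{split}).

By the Poincar\'e-Lelong formula, $\gamma(\eta)-dd^ce$ is the sum of two terms. One is $\lambda$ times the smooth part of the pull-back of (\ref{drift}). The other is $-K\sum n_j'(s)[D_j]$. Both are positive, so Proposition \ref{var} applies.

Let $z$ be a relative chart on $\cX$, and let $k\in{\cal Q}$. Define $\tilde w(y)$ like $w(z^{-1}(z(y)+k_r))$, with $F_q$ in place of $F$. It is smooth on compact subsets of the chart that avoid $p(D)$, for small $r$. Let $y$ move along a local holomorphic section of $\pi$, and let $\Xi$ be the pull-back of $\eps^n\sigma$ under the inverses of these embeddings. Proposition \ref{var} gives
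$$\cT_\lambda\tilde w+a\theta_0\geq-O(r)\,\omega$$
in the direction of the section. By continuity, this holds in all directions. Therefore
\begin{equation}\label{strict}\cT_\lambda\Big(\frac{\tilde w+a\lambda\rho_c}{1+a}+2\tau\chi\Big)\geq\Big(\frac{a\lambda}{1+a}-2\tau-O(r)\Big)\,\omega.\end{equation}

We now glue these local functions. Choose $M$ such that $\Psi-M<u+C_1$ for all the barriers. By (\ref{sing}) with $\varphi=W/(1+a)$, the function $\Phi'-\Psi-\tau\chi$ is bounded above on $\cM$. So $\Phi'<\Psi-M-2$ outside a compact set $K_1\subset\pi^{-1}(S)\setminus p(D)$.

Cover $K_1$ by finitely many charts $B_i\subset\subset B_i'$ whose closures avoid $p(D)$. Choose smooth functions $-1\leq\kappa_i\leq0$, equal to $0$ on $B_i$ and to $-1$ near $\partial B_i'$. For small $\delta'>0$, put
$$f_i=\frac{w_r^{z_i}+a\lambda\rho_c}{1+a}+2\tau\chi+\delta'\kappa_i.$$
For small $r$, Lemma \ref{charts} and (\ref{up}) give three facts on $\cM$.
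\begin{itemize}
\item On $B_i$, we have $f_i>\Phi'-\delta'$.
\item On $\overline{B_i'}$, we have $f_i<u+C_1+1$ over the compact set of each barrier $u$.
\item At each point of $\partial B_i'$, the value $f_i+\delta'/2$ is less than $\Psi-M$, or less than some $f_j$ such that $B_j$ contains the point. This follows from part $(b)$ of the lemma near $K_1$, and from part $(a)$ elsewhere.
\end{itemize}

These strict inequalities persist when we replace ${\cal Q}$ by a fine finite net and $F$ by $F_q$ with $q$ large. Let $\Phi^+$ be a regularized maximum, with a small parameter, of $\Psi-M$ and of the finitely many smooth functions so obtained. It is smooth off $D$ and equals $\Psi-M$ near $D$. By (\ref{strict}), it belongs to ${\cal R}$ if $\delta'$ and $r$ are small. The claim is proved.

\vspace{1ex}

\noindent{\bf Step 5. Iteration.} Take $\tau$ so small that $2\tau\frac{1+a}a\,p^*\omega\leq\eta_\psi/4$. Start from $\Phi_0=\Psi-M$, and put $\Phi_{j+1}=\Phi_j^+$. By Steps 1 and 4, $\Phi_j\leq\log v+C$ on $\cM$ for all $j$.

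Restrict to the fibre of $x$ and to the parameter $o$. By the choice of $\eps$, $\psi$ is $(\theta+\frac\lambda{1+a}\alpha)$-psh. So (\ref{sing}) gives $\Phi_0\geq\psi+R_0$, where $R_0=a\lambda\rho+\tau\chi-M'$ for some constant $M'$.

Suppose that $\Phi_j\geq\psi+R_j$, where $R_j$ is a constant plus a nonnegative combination of $\rho$ and $\chi$, with coefficients at most $a\lambda$ and $2\tau\frac{1+a}a$. Then $dd^cR_j\geq-\eta_\psi/2$, so $G=\psi+R_j+g_z$ is $\vartheta$-psh. By Lemma \ref{lower} and (\ref{psi}), the Wronskian of $\Phi_j$ satisfies
$$W\geq\psi+R_j+a(\log v-\lambda\rho-C)$$
off an analytic set. Since $\psi\leq0$, we get $\Phi_{j+1}\geq\psi+R_{j+1}$, where
$$R_{j+1}=\frac{R_j+a(\log v-C-1)}{1+a}+2\tau\chi.$$
This function has the same form as $R_j$, and $R_j$ converges to $\log v-C-1+2\tau\frac{1+a}a\chi$ off $p(D)$.

The model and $\chi$ do not depend on $\tau$. Choose $x'\in U\setminus p(D)$ with $\psi(x')>V_\lambda(x)-C$. Then take $\tau$ small and $j$ large. The function $\Phi_j-\log v-C$ has the required properties. \qed

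\noindent{\bf Proof of Theorem \ref{T2}.} By compactness and Hartogs' lemma, $V$ is upper semicontinuous. Let ${\cal S}$ be the set of upper semicontinuous functions $\Phi\leq V$ on $(\cX\setminus Z)\times O$ that satisfy $\theta+\cL\Phi\geq0$ in the viscosity sense. This means that $\theta+\cL f\geq0$ at every finite local maximum of $\Phi-f$, for $f$ smooth. By the usual stability of subsolutions, the regularized supremum $\Phi_*$ of ${\cal S}$ belongs to ${\cal S}$. We first show that
\begin{equation}\label{twosided}\Phi_*(\cdot,o)\geq V-C.\end{equation}

Fix $x\notin Z$ with $V(x)>-\infty$, and let $\lambda_j\to0$. By Proposition \ref{semi}, there are $x_j\to x$ with $t_j=\pi(x_j)\notin\Sigma$ and $V_{\lambda_j}(x_j)\geq V(x)-2$. Choose subharmonic functions $h_j\leq0$ that equal $-\infty$ on $\Sigma$, with $h_j(t_j)\geq-1$. Let $S_j$ be the part of $\{h_j\geq-j\}$ in a fixed, slightly smaller closed disc, over whose interior we now work.

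Apply Proposition \ref{main} to $\lambda_j,S_j,x_j$ and to shrinking neighbourhoods of $x_j$. Call the resulting functions $\Phi_j$. Extend $\Phi_j+h_j$ by $-\infty$ outside $\pi^{-1}(S_j)$, and set
$$\Phi(y)=\limsup_{j\to\infty,\ y'\to y}(\Phi_j+h_j)(y').$$
Then $\Phi\leq V$ by Hartogs' lemma, and $\Phi(x,o)\geq V(x)-C$.

A finite strict local maximum of $\Phi-f$ is a limit of local maxima of $\Phi_j+h_j-f$, along a subsequence. At these points $h_j$ stays bounded below, so they remain local maxima when the truncation outside $S_j$ is removed. As $h_j$ is psh, we get $\cT_{\lambda_j}f\geq\cT_{\lambda_j}\Phi_j\geq0$ there. In the limit, $\theta+\cL f\geq0$. Thus $\Phi\in{\cal S}$, and (\ref{twosided}) follows.

It remains to eliminate the parameter. Choose a smooth function $Q\geq0$ near $\overline O$ with $Q(o)=0$, and with $Q>C$ outside a compact subset of $O$. Put
$$\Phi(x)=\sup_{(s,g)\in O}\big(\Phi_*(x,s,g)-Q(s,g)\big).$$
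By (\ref{twosided}), we have $V-C\leq\Phi\leq V$, and the supremum is attained in that compact subset. So $\Phi$ is upper semicontinuous. A local maximum of $\Phi-f$ yields a local maximum of $\Phi_*-f-Q$, where $\theta+dd^cf+\cL Q\geq0$. We have $\cL Q\leq C'\iota$ for some constant $C'$. Hence $\Phi+C'|t|^2$ is $\theta$-psh on $\cX\setminus Z$.

This function is bounded above, so it extends across $Z$. The two bounds extend as well, since on each fibre they are inequalities between quasi-psh functions. \qed

\subsection{Extension of sections}\label{S7}

The usual $L^2$ extension theorems require a K\"ahler total space. The following qualitative version holds under $(\star)$. Like [CDM17], it combines approximate solutions of the $\db$-equation with the Hausdorff property of cohomology.

\begin{The}\label{ext} Let $B\to\cX$ be a line bundle with a psh weight $\varphi$. Let $s$ be a section of $K_{X_0}+B$ such that $|s|^2e^{-p\varphi}$ is locally integrable on $X_0$ for some $p>1$. Then $s$ extends to a neighbourhood of $X_0$.
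\end{The}

\pf By the local Ohsawa-Takegoshi theorem in the form of [Dem00], $s$ has local extensions $s_i$ such that $|s_i|^2e^{-p\varphi}|t|^{2b-2}$ is integrable for every $b>0$. Glue them by a partition of unity into a smooth section $\tilde s$ of $K_\cX+B$, and write $\db\tilde s=t\Lambda$. The form $\Lambda$ is smooth and $\db$-closed. H\"older's inequality, applied to the bounded functions $(s_i-s_j)/t$, shows that $|\Lambda|^2e^{-\varphi}|t|^{-c}$ is integrable for some $c>0$.

It suffices to show that $\Lambda$ is exact near $X_0$: if $\Lambda=\db u$, then $\tilde s-tu$ is the required extension.

Suppose it is not. By Grauert's coherence theorem and Krull's lemma, there is $k$ such that $\{\Lambda\}\notin t^kH^1(\cX,K_\cX+B)$. This subspace is closed. The cohomology groups of $\cX$ are Hausdorff, so Serre duality applies. It gives smooth compactly supported $B^{-1}$-valued forms $\xi$ and $\xi'$, of types $(0,n)$ and $(0,n-1)$, such that
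$$\db\xi=0,\qquad t^k\xi=\db\xi',\qquad\int_\cX\Lambda\wedge\xi=1.$$
Let $\kappa_r=\kappa(|t|/r)$, where $\kappa$ is a cut-off function supported in $[0,1]$ and equal to $1$ near $0$. For small $\eps$ and $r$, put
$$f=\kappa_\eps\Lambda+\db\kappa_\eps\wedge\tilde s/t,\qquad\xi_r=\kappa_r\xi+\db\kappa_r\wedge\xi'/t^k.$$
These forms are cohomologous to $\Lambda$ and $\xi$ respectively, so $\int f\wedge\xi_r=1$.

Let $M$ be large. By (R), there is a weight $\varphi_M\geq\varphi$ with analytic singularities and curvature $\geq-\omega/M$, bounded above uniformly in $M$. Remove $Z$ and the poles of $\varphi_M$ from $\cX$. By the construction of [Dem82], there is a quasi-psh function $\chi$ such that
$$\omega_M=\alpha+dd^c(\rho+\chi)+M\iota\geq\omega+M\iota$$
is a complete Hermitian metric on the remaining set. Scaling $\chi$ down, we keep the mass of $\omega_M-M\iota$ near $X_0$ bounded independently of $M$.

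By Lemma \ref{forms}, each term of $\partial\omega_M=\partial\alpha$ contains $dt$ or $d\bar t$, and $dd^c\omega_M$ is divisible by $\iota$. Hence $|\partial\omega_M|^2+|dd^c\omega_M|\leq C/M$ in the metric $\omega_M$. The torsion term in the Bochner-Kodaira-Nakano identity of [Dem86] is therefore $O(1/M)$.

Use the weight $\varphi_M+b\log(|t|^2+\eps^2)$. On $(n+1,1)$-forms, the sum of the curvature and torsion terms and of $CM^{-1}{\rm Id}$ dominates the curvature operator of
$$\Theta=\frac\omega M+\frac{b\,\eps^2}{(|t|^2+\eps^2)^2}\,\iota.$$
The $L^2$ existence theorem with an error term ([Dem00], [CDM17]) gives $f=\db u+f'$. Here $u$ and $f'$ are square integrable for $\omega_M$, and
$$\|f'\|^2_{\omega_M}\leq\frac CM\,\eps^{-2b}\int|f|^2_\Theta\,e^{-\varphi}\,dV_\Theta\leq C_b\,\eps^{-2b}\big(\eps^c+M^{-1}\eps^{-2b}\big).$$
We have dropped the weight on the left, since it is bounded above. Taking $\eps^c=1/M$, we get $\|f'\|^2_{\omega_M}\leq C_bM^{-1+4b/c}$.

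In dimension $n+1$, the squared $L^2$ norm of a $(0,n)$-form is linear in the metric, and $\iota\wedge\db\kappa_r=0$. Therefore
$$\|\xi_r\|^2_{\omega_M}\leq C(Mr^2+r^{-2k-2})=2C\,M^{1-\frac1{k+2}}\qquad\mbox{for }r=M^{-\frac1{2k+4}}.$$
By completeness, $\int\db u\wedge\xi_r=0$. Hence
$$1=\Big|\int f'\wedge\xi_r\Big|^2\leq C_b\,M^{\frac{4b}c-\frac1{k+2}}.$$
For small $b$ and large $M$, this is a contradiction. \qed

\noindent{\bf Proof of Theorem \ref{T1}.} It is enough to treat the fibre $X_0$. Let $m\beta$ be the curvature form of $L$, and let $s\neq0$ be a section of $mK_{X_0}+L$. The function $\frac1m\log|s|^2$ is $\theta$-psh on $X_0$. Theorem \ref{T2} therefore gives a $\theta$-psh function $\Phi$ near $X_0$ such that $|s|^2e^{-m\Phi}$ is bounded on $X_0$.

The weight $(m-1)\Phi$ defines a metric on $B=(m-1)K_{\cX/\Delta}+L$ with curvature $(m-1)(\theta+dd^c\Phi)+\beta\geq0$. Theorem \ref{ext} applies with $p=m/(m-1)$, or with any $p$ if $m=1$. So $s$ extends.

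Thus $h^0(X_t,mK_{X_t}+L)$ is lower semicontinuous in $t$. It is upper semicontinuous by Grauert's theorem, hence constant. \qed

\vspace{2ex}

\noindent{\bf\Large References}

\vspace{1ex}

{\small\setlength{\parindent}{0pt}\setlength{\parskip}{0.8ex}

[BB10] R. Berman, S. Boucksom --- {\it Growth of Balls of Holomorphic Sections and Energy at Equilibrium} --- Invent. Math. {\bf 181} (2010).

[BEGZ10] S. Boucksom, P. Eyssidieux, V. Guedj, A. Zeriahi --- {\it Monge-Amp\`ere Equations in Big Cohomology Classes} --- Acta Math. {\bf 205} (2010).

[Ber19] R. Berman --- {\it From Monge-Amp\`ere Equations to Envelopes and Geodesic Rays in the Zero Temperature Limit} --- Math. Z. {\bf 291} (2019).

[BK07] Z. B\l ocki, S. Ko\l odziej --- {\it On Regularization of Plurisubharmonic Functions on Manifolds} --- Proc. Amer. Math. Soc. {\bf 135} (2007).

[Bou02] S. Boucksom --- {\it On the Volume of a Line Bundle} --- Internat. J. Math. {\bf 13} (2002).

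[BP10] B. Berndtsson, M. P\u aun --- {\it Bergman Kernels and Subadjunction} --- arXiv:1002.4145.

[CDM17] J. Cao, J.-P. Demailly, S. Matsumura --- {\it A General Extension Theorem for Cohomology Classes on Non Reduced Analytic Subspaces} --- Sci. China Math. {\bf 60} (2017).

[CP20] J. Cao, M. P\u aun --- {\it Infinitesimal Extension of Pluricanonical Forms} --- arXiv:2012.05063.

[CRW26] J. Chen, S. Rao, K. Wang --- {\it Matsumura's Extension Problem for Pluricanonical Forms in K\"ahler Families I} --- arXiv:2609.40040.

[DDL21] T. Darvas, E. Di Nezza, C. H. Lu --- {\it Log-concavity of Volume and Complex Monge-Amp\`ere Equations with Prescribed Singularity} --- Math. Ann. {\bf 379} (2021).

[Dem82] J.-P. Demailly --- {\it Estimations $L^2$ pour l'op\'erateur $\db$ d'un fibr\'e vectoriel holomorphe semi-positif au-dessus d'une vari\'et\'e k\"ahl\'erienne compl\`ete} --- Ann. Sci. \'Ecole Norm. Sup. {\bf 15} (1982).

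[Dem86] J.-P. Demailly --- {\it Sur l'identit\'e de Bochner-Kodaira-Nakano en g\'eom\'etrie hermitienne} --- Lecture Notes in Math. {\bf 1198}, Springer, 1986.

[Dem92] J.-P. Demailly --- {\it Regularization of Closed Positive Currents and Intersection Theory} --- J. Alg. Geom. {\bf 1} (1992).

[Dem00] J.-P. Demailly --- {\it On the Ohsawa-Takegoshi-Manivel $L^2$ Extension Theorem} --- Progr. Math. {\bf 188}, Birkh\"auser, 2000.

[DGG23] E. Di Nezza, V. Guedj, H. Guenancia --- {\it Families of Singular K\"ahler-Einstein Metrics} --- J. Eur. Math. Soc. {\bf 25} (2023).

[DNWZ26] F. Deng, J. Ning, Z. Wang, X. Zhou --- {\it Invariance of Plurigenera for K\"ahler Families with Nef Canonical Bundles} --- arXiv:2609.37804.

[DP04] J.-P. Demailly, M. P\u aun --- {\it Numerical Characterization of the K\"ahler Cone of a Compact K\"ahler Manifold} --- Ann. of Math. {\bf 159} (2004).

[Fuj78] A. Fujiki --- {\it Closedness of the Douady Spaces of Compact K\"ahler Spaces} --- Publ. RIMS {\bf 14} (1978).

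[HL26] Z. Hu, K. Liu --- {\it Invariance of Log Plurigenera in Families of Compact K\"ahler Manifolds} --- arXiv:2611.34933.

[Lev83] M. Levine --- {\it Pluri-canonical Divisors on K\"ahler Manifolds} --- Invent. Math. {\bf 74} (1983).

[LPWZ26] Y. Li, M. P\u aun, Z. Wang, X. Zhou --- {\it Psh Variation of Singular K\"ahler-Einstein Metrics and Invariance of Plurigenera for Smooth K\"ahler Families} --- arXiv:2610.07826.

[LR26] Y. Li, S. Rao --- {\it Invariance of Plurigenera under the Good Zariski Decomposition Assumption} --- arXiv:2611.36175.

[LW26] K. Liu, X. Wan --- {\it Invariance of Logarithmic Plurigenera and Adjoint Volumes in K\"ahler Families} --- arXiv:2610.26519.

[Pau07] M. P\u aun --- {\it Siu's Invariance of Plurigenera: a One-Tower Proof} --- J. Differential Geom. {\bf 76} (2007).

[Pop06] D. Popovici --- {\it Effective Local Finite Generation of Multiplier Ideal Sheaves} --- arXiv preprint, March 2006.

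[RT22] S. Rao, I-H. Tsai --- {\it Invariance of Plurigenera and Chow-type Lemma} --- Asian J. Math. {\bf 26} (2022).

[Siu98] Y.-T. Siu --- {\it Invariance of Plurigenera} --- Invent. Math. {\bf 134} (1998).

[Siu02] Y.-T. Siu --- {\it Extension of Twisted Pluricanonical Sections with Plurisubharmonic Weight and Invariance of Semipositively Twisted Plurigenera for Manifolds Not Necessarily of General Type} --- Complex Geometry (G\"ottingen, 2000), Springer, 2002.

[Yau78] S.-T. Yau --- {\it On the Ricci Curvature of a Compact K\"ahler Manifold and the Complex Monge-Amp\`ere Equation I} --- Comm. Pure Appl. Math. {\bf 31} (1978).

}

\end{document}
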